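\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Gate}{\operatorname{Gate}}
\newcommand{\Comp}{\operatorname{Comp}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title[Sensitivity and the F\o lner property of balls]{Sensitivity and the F\o lner property of balls\\ in finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F69, 20F65, 43A07, 54E52}
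\keywords{Baire category; Growth of groups; F\o lner sequence; Marked groups}

\begin{abstract}
We study the ratios between the volumes of consecutive balls as a sequence of continuous observables on a Baire space of groups. A sensitivity criterion yields groups of exponential growth in which a subsequence of the balls is a F\o lner sequence. The same construction provides a group of subexponential growth whose balls do not form a F\o lner sequence: along a sequence of radii, almost all of the ball lies on its boundary sphere.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Balls as F\o lner sets}
Let $G$ be a group with a finite symmetric generating set $S$, let $B(n)$ be the ball of radius $n$ in the word metric, and put
$$\varphi_n=\frac{|B(n+1)|}{|B(n)|}.$$
The balls $B(n_i)$ form a F\o lner sequence if and only if $\varphi_{n_i}\to1$. If $G$ has subexponential growth then $\liminf\varphi_n=1$, which is the classical reason why such groups are amenable \cite{AS}. In summary,
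\begin{equation}\label{eq:implications}
\lim_n\varphi_n=1\quad\Rightarrow\quad\text{subexponential growth}\quad\Rightarrow\quad\liminf_n\varphi_n=1.
\end{equation}
Whether these implications can be reversed are long-standing questions (see \cite[Chapter VII]{dlH} and \cite{Gri14} for this circle of problems).

\begin{question}\label{q1}
Can a subsequence of the balls be F\o lner in a group of exponential growth?
\end{question}

\begin{question}\label{q2}
Do the balls form a F\o lner sequence in every group of subexponential growth?
\end{question}

For groups of polynomial growth the answer to Question~\ref{q2} is positive, by the theorems of Gromov and Pansu \cite{Gro,Pan}; Tessera \cite{Tes} obtained a polynomial rate from volume doubling alone. Groups for which $(\varphi_n)$ diverges are known \cite{GH}, but the standard examples are non-amenable, so their ratios stay away from $1$. Since Grigorchuk's discovery of intermediate growth \cite{Gri84}, many growth functions have been computed or prescribed, including strongly oscillating ones \cite{BE12,BE14,Bri,KP}. These results describe $|B(n)|$ at best up to a linear change of the radius, which is too coarse to compare consecutive balls. To the best of our knowledge, both questions have remained open. We show that neither implication in \eqref{eq:implications} can be reversed.

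\subsection{Sensitivity and groups of exponential growth}
Carvalho, Coelho, Salgado and Varandas \cite[Theorem A]{CCSV} proved that a uniformly bounded sequence of continuous functions on a Baire metric space diverges generically if its accumulation values on two dense sets are uniformly apart. They applied this to ergodic averages. We use the following similar notion on a space whose points are groups.

\begin{definition}
Let $(\varphi_n)$ be a sequence of continuous real functions on a Baire space $\Omega$, and let $\alpha<\beta$. The space is \emph{$(\alpha,\beta)$-sensitive} if, for all $\vep>0$ and $N\in\mathbb N$, the open sets $\bigcup_{n\geqslant N}\{\varphi_n<\alpha+\vep\}$ and $\bigcup_{n\geqslant N}\{\varphi_n>\beta-\vep\}$ are dense.
\end{definition}

Intersecting countably many of these sets, one sees that a Baire generic point of a sensitive space satisfies
\begin{equation}\label{eq:baire}
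\liminf_n\varphi_n\leqslant\alpha\qquad\text{and}\qquad\limsup_n\varphi_n\geqslant\beta.
\end{equation}

Given finite groups $X$ and $Y$, a group \emph{marked by $(X,Y)$} is a quotient of the free product $X*Y$. Its generating set $S$ is the image of $X\cup Y$. A family $(G_\omega)$ of such groups is \emph{continuous} if the triviality in $G_\omega$ of each word is a locally constant function of $\omega$. In that case each $\varphi_n$ is continuous in $\omega$. Let $\Omega$ be the Baire space of all sequences of non-negative integers.

\begin{maintheorem}\label{thmA}
There are $\beta>1$ and a continuous family $(G_\omega)_{\omega\in\Omega}$ of residually finite marked groups such that:
\begin{itemize}
\item[$(i)$] $\lim_n|B(n)|^{1/n}\geqslant\beta$ in every $G_\omega$;
\item[$(ii)$] $\Omega$ is $(1,\beta)$-sensitive with respect to the ratios $\varphi_n$.
\end{itemize}
In particular, for a Baire generic $\omega$, the group $G_\omega$ has exponential growth and a subsequence of its balls is a F\o lner sequence.
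\end{maintheorem}

\subsection{Oscillation in groups of subexponential growth}
The groups $G_\omega$ are infinite towers of wreath constructions. Sensitivity comes from the fact that a deep level of the tower, invisible on small balls, creates a corner in the function $\log|B(n)|$: a steep rise followed by a plateau. For Theorem~\ref{thmA} we carry the plateau to the top of the tower. Carrying the steep rise, with a loss that does not depend on the depth, is more delicate. We do it for an explicit parameter, so no category argument is needed in the next result.

\begin{maintheorem}\label{thmB}
For every $\vep>0$ there are a residually finite group of subexponential growth and a finite symmetric generating set $S$, with $|S|>1/\vep$, such that
$$\limsup_{n\to+\infty}\frac{|B(n+1)|}{|B(n)|}\geqslant|S|^{1-\vep}.$$
\end{maintheorem}

The exponent is essentially optimal, since $\varphi_n\leqslant|S|+1$ in any group. As a consequence, averages over balls may display historic behavior in the simplest uniquely ergodic action.

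\begin{maincorollary}\label{corC}
There are a group of subexponential growth, a finite symmetric generating set and a transitive action on two points for which the ball averages of every non-constant function diverge at both points.
\end{maincorollary}

\begin{remark}
The parity constraint that slows down the growth in Subsection~\ref{ss:gates} is a form of Grigorchuk's relation $bcd=1$. Estimating growth by counting crossings of a linear Schreier graph is an idea of Nekrashevych \cite{Nek}, and the use of permutational wreath products to control growth is due to Bartholdi and Erschler \cite{BE12}. Our statements concern specific generating sets, and they do not decide Question~\ref{q2} for the first Grigorchuk group.
\end{remark}

Section~\ref{se:groups} contains the construction of the groups and Section~\ref{se:corners} introduces corners. The three main statements are proved in Sections~\ref{se:A}, \ref{se:B} and \ref{se:C}.

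\section{Towers of wreath constructions}\label{se:groups}

All letter groups $X,Y$ will be finite powers of $Z=\Sym(3)$. When a factor $Z$ is said to act by an involution, it does so through the sign homomorphism. The symbols $|X|,|Y|$ denote the orders of the abstract groups, whereas products of $X$ and $Y$ are taken in the marked group. Unless stated otherwise, $C$ denotes an absolute constant whose value may change.

For a marked group $G$, put
$$E(n)=Y(XY)^n,\qquad f_G(n)=\log|E(n)|,\qquad\rho(G)=\lim_n\frac{f_G(n)}n=\inf_{n\geqslant1}\frac{f_G(n)}n.$$
The function $f_G$ is non-decreasing and subadditive, with increments at most $\log(|X||Y|)$. For $n\geqslant1$,
\begin{equation}\label{eq:balls}
B(2n)\subset E(n)\subset B(2n+1),\qquad E(n)\subset YB(2n-1)Y.
\end{equation}

From a group $G'$ marked by $(X',Y')$ we will build subgroups of $G'^{\,V}\rtimes\Sym(V)$, where $V$ is a finite set of \emph{sites}. Each site initially holds a \emph{token} with label $1\in G'$. A letter multiplies on the right the labels of the tokens at certain sites, which we call a \emph{delivery}, and then permutes the tokens. A group element is determined by the resulting permutation and labels. Only letters of $X$ will make deliveries, and only at sites fixed by all of $X$. Therefore the rules below define homomorphisms on $X$ and on $Y$. A word representing an element of $E(n)$ consists of $n$ \emph{steps}, each a $Y$-letter followed by an $X$-letter, and a last $Y$-letter.

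\subsection{The conveyor}
Given $k\geqslant1$, define $\Conv_k(G')$ by
$$V=\mathbb Z/2k\mathbb Z,\qquad X=Z\times X'\times Y',\qquad Y=Z^4.$$
The first factor of $X$ acts by $i\mapsto-i$. The $X'$-component is delivered at site $0$, and the $Y'$-component at site $k$. The first factor of $Y$ acts by $i\mapsto1-i$, and the others act trivially.

Let $W_{X'}(\ell)$ and $W_{Y'}(\ell)$ be the alternating products $X'Y'X'\cdots$ and $Y'X'Y'\cdots$ with $\ell$ factors. Set $a(\ell)=\log|W_{X'}(\ell)|+\log|W_{Y'}(\ell)|$. Then
\begin{equation}\label{eq:a}
0\leqslant f_{G'}(\lceil\ell/2\rceil)+f_{G'}(\lfloor\ell/2\rfloor)-a(\ell)\leqslant3\log|Y'|.
\end{equation}
A bar over a function on the integers denotes its piecewise linear interpolation.

\begin{lemma}\label{le:conv}
If $G=\Conv_k(G')$, then $0\leqslant f_G(n)-k\,\bar a(n/k)\leqslant\log(16k^3)$ for all $n$.
\end{lemma}

\begin{proof}
Write $n=qk+r$ with $0\leqslant r<k$, so that $k\bar a(n/k)=r\,a(q+1)+(k-r)a(q)$. Number the steps from $0$ to $n-1$. At the delivery of step $t$, the token that started at $i$ is at $\pm(i+p_t)$, where $p_t\in\mathbb Z$ and $|p_{t+1}-p_t|\leqslant1$. Thus token $-p_t$ receives a letter of $X'$ and token $k-p_t$ receives a letter of $Y'$.

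If both reflections are always applied, the tokens rotate by one site per step. Then $r$ pairs of tokens receive arbitrary labels in $W_{X'}(q+1)\times W_{Y'}(q+1)$, and the other $k-r$ pairs receive arbitrary labels in $W_{X'}(q)\times W_{Y'}(q)$. This proves the lower bound.

For a general word, let $I\subset J$ be the intervals formed by the first $r$ and the first $k$ distinct values of $p_t$, prolonging the walk if necessary. The $j$-th new value $p$, where $0\leqslant j<k$, appears at a step $t\geqslant j$. At that step the tokens $-p$ and $k-p$ get their first deliveries, in $X'$ and $Y'$ respectively. Deliveries of different types to one token are at least $k$ steps apart. So the labels of this pair lie in $W_{X'}(q+1)\times W_{Y'}(q+1)$ if $p\in I$, and in $W_{X'}(q)\times W_{Y'}(q)$ otherwise. There are at most $(2k)^2$ choices for $(I,J)$ modulo $2k$, and at most $4k$ for the permutation.
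\end{proof}

\subsection{The gates}\label{ss:gates}
Given an odd $m\geqslant3$, define $\Gate_m(G')$ by
$$V=\{0,\dots,2m+1\},\qquad X=Z^{m-1}\times X'\times Y',\qquad Y=Z^{m+1}.$$
For $0\leqslant i\leqslant m$, \emph{cell} $i$ is the pair $\{2i,2i+1\}$. The factors of $Y$ act by the transpositions of the cells. For $1\leqslant g\leqslant m$, \emph{gate} $g$ is the transposition of $2g-1$ and $2g$. The factor $Z^{m-1}$ is mapped onto the group of products of an even number of gates. The gates that occur in a letter are \emph{open} and the others are \emph{closed}. Since $m$ is odd, every letter leaves some gate closed. The $X'$-component is delivered at site $0$, and the $Y'$-component at site $2m+1$.

Write $x_+=\max(x,0)$ and
$$u(n)=n-\Big\lceil\frac{(n-2m)_+}{m}\Big\rceil,\qquad\Sigma_N(v)=\log\sum_{n_1+\dots+n_N=v}\exp\Big(\sum_if_{G'}(n_i)\Big).$$
Note that $u(n)\leqslant\lfloor(1-1/m)n\rfloor+2$, with equality for $n\geqslant2m$, and that $\Sigma_N$ is non-decreasing.

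\begin{lemma}\label{le:gate}
Let $G=\Gate_m(G')$ and $N=2m+2$.
\begin{itemize}
\item[$(a)$] $f_G(n)\leqslant\log N!+\Sigma_N(u(n))$ for all $n$.
\item[$(b)$] If $n\geqslant2m$ is a multiple of $m$, then in $n$ steps one can deliver $u(n)$ arbitrary letters of $X'$ to the $N$ tokens in a cyclic order. Each token receives an arbitrary letter of $Y'$ between two consecutive ones of its letters of $X'$, and all other deliveries are trivial. In particular, $f_G(n)\geqslant N(f_{G'}(q)-2\log|Y'|)$ if $u(n)\geqslant Nq$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ Color all tokens blue at the start. At each delivery, the token at site $0$ becomes red and the token at site $2m+1$ becomes blue. A token that changes from blue to red $n_i$ times has its label in $Y'(X'Y')^{n_i}$. So it suffices to show that the total number $U$ of such changes is at most $u(n)$.

Clearly $U\leqslant n$, so assume $n\geqslant2m$ and number the steps from $1$ to $n$. There are $2g$ sites to the left of gate $g$. No red token crosses this gate before step $g+1$, so until then the crossings do not increase the supply of blue tokens on its left. A token that crosses it leftwards after step $n-g$ cannot reach site $0$ in time for a delivery. Hence
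$$U\leqslant2g+(n-2g-c_g)=n-c_g,$$
where $c_g$ is the number of steps in $[g+1,n-g]$ at which gate $g$ is closed. Each step in $[m+1,n-m]$ contributes to some $c_g$, and so $\max_gc_g\geqslant(n-2m)/m$.

$(b)$ At step $t$, close only the gate $g\equiv t\pmod m$. We call each token \emph{inbound} or \emph{outbound} and maintain the following arrangement. Before step $t$, each cell holds one token of each kind, except that cell $g-1$ holds two inbound tokens if $g\geqslant2$.

The $Y$-letter places an inbound token on the left site of every cell, choosing the one that arrived first if there are two. Each open gate then moves an inbound token to the left and an outbound token to the right. If gate $1$ is open, the token at site $0$ is \emph{served} a letter of $X'$ and becomes outbound. If gate $m$ is open, the token at site $2m+1$ receives a letter of $Y'$ and becomes inbound. After the step, cell $g$ holds two inbound tokens if $g<m$, and all other cells hold one of each kind, as required.

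List the inbound tokens from left to right, and then the outbound tokens from right to left. The only change in this list is that a served token moves from its head to its tail. So tokens are served cyclically, and each visits site $2m+1$ between two services.

This schedule makes a service at all steps except the $n/m$ steps $t\equiv1$. We recover two of these. At step $1$, serve the outbound token of cell $0$, which is the tail of the list. Before step $n-m+1$, the next $m$ tokens of the list lie in the cells $0,\dots,m-1$, one in each. Keep only gate $m$ closed during the last $m$ steps. These tokens can then be moved one cell to the left per step, and all of them are served. The total is $n-n/m+2=u(n)$.
\end{proof}

\subsection{The compressor}
The previous constructions enlarge the letter group. The next one reduces it. Suppose that $X'=W^3$, with $W=Z^h$, and that $Y'=Z^4$. Take the sites, cells and gates of $\Gate_3$, and add a ninth site $*$ to cell $0$. Let
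$$X=Z^2\times W^2\times Y',\qquad Y=Z^4.$$
The first factor of $Y$ now acts as the full symmetric group of $\{*,0,1\}$. The component $(a,b)\in W^2$ delivers $(a,b,1)$ at site $0$ and $(b,1,a)$ at site $*$. The other factors act as in $\Gate_3$. Finally, we also record the product of all $X$-letters. This defines a marked subgroup $\Comp(G')$ of $X\times(G'^{\,V}\rtimes\Sym(V))$, in which $X$ embeds.

\begin{lemma}\label{le:comp}
Let $G=\Comp(G')$ and $\lambda=\log|X|$. Then, for all $n$ and all even $q\geqslant2$,
$$f_G(n)\leqslant C\lambda+\Sigma_9(\lfloor2n/3\rfloor+9),\qquad f_G(27q/2+2)\geqslant9f_{G'}(q)-C\lambda.$$
\end{lemma}

\begin{proof}
Color the tokens as before, with both $0$ and $*$ turning them red. Some gate is open in at most $2n/3$ steps, so there are at most $2n/3+9$ changes from blue to red. This gives the upper bound.

For the lower bound, use the periodic schedule of Lemma~\ref{le:gate}$(b)$ and treat cell $0$ as a first-in, first-out queue. The tokens leave this cell in a cyclic order $T_1,T_2,\dots$, with $T_{i+9}=T_i$, and visit site $7$ before they return. Token $T_{2i-1}$ leaves at step $3i-1$ and token $T_{2i}$ at step $3i$. Make trivial deliveries in the first two steps. For $i\geqslant1$, let the sites $(0,*)$ hold
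$$(T_{2i+1},T_{2i+2}),\qquad(T_{2i+2},T_{2i+1}),\qquad(T_{2i+3},T_{2i+2})$$
at the steps $3i$, $3i+1$, $3i+2$, respectively. Let $(a_j,b_j)$ be the component used at step $3i-1+j$. During their stays in cell $0$, the tokens $T_{2i+1}$ and $T_{2i+2}$ receive
$$(a_0a_1b_2,\;b_0b_1,\;a_2)\qquad\text{and}\qquad(b_1a_2b_3,\;b_2,\;a_1a_3).$$
Given $a_0,b_0$, these two triples take any prescribed values if we solve successively for $b_2,a_2,b_1,a_1,b_3,a_3$.

Doing this for $i\leqslant9q/2$ gives each token an arbitrary label in $X'(Y'X')^{q-1}$. The only side effect is that the last step multiplies the label of $T_{9q+3}$ by an element of $X'$. This reduces the count by a factor of at most $|X'|\leqslant e^{2\lambda}$.
\end{proof}

These three lemmas and \eqref{eq:a} imply that
\begin{equation}\label{eq:rates}
\rho(\Conv_kG')=\rho(G'),\qquad\rho(\Gate_mG')=\big(1-\tfrac1m\big)\rho(G'),\qquad\rho(\Comp G')=\tfrac23\rho(G').
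\end{equation}

\subsection{The towers}
Fix odd integers $m_j$ with $3\leqslant m_j\leqslant2j^2+3$ for $j\geqslant0$, and a large integer $h_0$. Put
$$h_{j+1}=\lfloor3h_j/2\rfloor-m_j-6,\qquad X_j=Z^{2h_j+6},\qquad\lambda_j=\log|X_j|.$$
Since $\sum_j(2/3)^j(m_j+7)\leqslant C$, we have
\begin{equation}\label{eq:h}
(h_0-C)(3/2)^j\leqslant h_j\leqslant h_0(3/2)^j.
\end{equation}
For $G'$ marked by $(X_{j+1},Z^4)$, define the \emph{stages}
$$\St_{j,0}(G')=\Comp(G'),\qquad\St_{j,k}(G')=\Comp(\Conv_k(\Gate_{m_j}(G')))\quad(k\geqslant1).$$
In both cases the first letter group of the argument of $\Comp$ has at most $2h_{j+1}+2m_j+11\leqslant3h_j$ factors. We complete it to $(Z^{h_j})^3$ with factors that act trivially. Thus each stage is marked by $(X_j,Z^4)$.

\begin{lemma}\label{le:local}
For every word $w\in X_i*Z^4$ there is $J$ such that, for each $\omega\in\Omega$, the triviality of $w$ in $\St_{i,\omega_i}\circ\dots\circ\St_{J-1,\omega_{J-1}}(G')$ does not depend on $G'$.
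\end{lemma}

\begin{proof}
In each construction, a word is trivial if and only if its permutation and its recorded product (if any) are trivial, and its labels are trivial in $G'$. As words in $X'*Y'$, the labels do not depend on $G'$. A word with $n$ letters from $X$ has labels with at most $n$ syllables. In the compressor they have at most $\lceil n/4\rceil$ syllables, because deliveries of different types to a token are at least four steps apart. So after a number of stages that depends only on $w$, all labels are single letters. The triviality of a single letter in the next compressor does not depend on its argument, since $X$ embeds and $Y$ only permutes tokens.
\end{proof}

Let $G_{\omega,i}$ be the quotient of $X_i*Z^4$ by the words that are trivial for all large $J$, and put $G_\omega=G_{\omega,0}$. By the lemma and its proof, the family $(G_\omega)$ is continuous and
$$G_{\omega,i}=\St_{i,\omega_i}(G_{\omega,i+1}).$$
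Taking $G'$ trivial gives finite quotients of $G_\omega$, and every non-trivial element survives in one of them. So $G_\omega$ is residually finite.

\section{Corners}\label{se:corners}

The upper levels of a tower may share their steps unevenly among the tokens. A feature of $f_G$ survives only if this is not profitable, which motivates the next definition. Given a marked group $G$ and $n\geqslant1$, write $d(t)=f_G(n+t)-f_G(n)$ for integers $t\geqslant-n$, and
$$D_{K,A}(e)=\max\Big\{\sum_{i=1}^K\big(d(t_i)+A\sqrt{|t_i|}\big)\colon\ \sum_{i=1}^Kt_i\leqslant e\Big\}.$$
This quantity is non-decreasing in $e$ and in $K$.

\begin{definition}
The radius $n$ is a \emph{$(K,s,\delta)$-corner} of $G$ if, for $A=1+3\log|Y|$,
$$D_{K,A}(-1)\leqslant-s,\qquad D_{K,A}(0)\leqslant0,\qquad D_{K,A}(1)\leqslant\delta.$$
\end{definition}

Gates create corners.

\begin{lemma}\label{le:create}
There is an absolute constant $C_0$ with the following property. Let $G'$ be marked by $(X',Z^4)$. If $X'$ embeds in $G'$ and $\lambda'=\log|X'|\geqslant C_0m^3$, then $2m$ is a $(K,\lambda'-C_0m^2,C_0m^3)$-corner of $G=\Gate_m(G')$ for every $K$.
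\end{lemma}

\begin{proof}
By Lemma~\ref{le:gate}$(b)$, one can serve $2m$ distinct tokens in $2m$ steps, so $f_G(2m)\geqslant2m\lambda'$. Since $f_{G'}(n)\leqslant n\lambda'+C(n+1)$, part $(a)$ gives $f_G(n)\leqslant\lambda'u(n)+C(m^2+n)$. Hence there is $c=Cm^2$ such that, at the radius $2m$,
$$d(t)+A\sqrt{|t|}\leqslant\lambda'\big(t-\lceil t_+/m\rceil\big)+c|t|.$$
Choose $C_0$ with $C_0m^3\geqslant2cm$.

Take a vector $(t_i)$ with sum at most $e$. Let $P$ be the sum of its positive entries, $-Q$ the sum of its negative entries, and $\nu=\lceil P/m\rceil$. Using $Q\geqslant P-e$ and $P\leqslant m\nu$, we get
$$\sum_i\big(d(t_i)+A\sqrt{|t_i|}\big)\leqslant\lambda'(P-\nu-Q)+c(P+Q)\leqslant(\lambda'-c)e-\nu(\lambda'-2cm).$$
This settles the cases $e=-1$ and $e=0$. For $e=1$, the last expression is at most $2cm$ if $\nu\geqslant1$, and the middle one is at most $0$ if $\nu=0$.
\end{proof}

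A conveyor stretches a corner. For $k\geqslant2$, let $\pi(t)=\min\big(|t|,\sqrt{k|t|/2}\big)$. This function is subadditive, $1$-Lipschitz and concave on $[0,+\infty)$, and $\pi(t)\geqslant\sqrt{|t|}$ for integers $t$.

\begin{lemma}\label{le:stretch}
Let $n_0$ be a $(2K,s,\delta)$-corner of $H$, and let $G=\Conv_k(H)$ with $k\geqslant2$. Put $n_1=2kn_0$ and $d_1(t)=f_G(n_1+t)-f_G(n_1)$. If $\sum_{i=1}^Kt_i\leqslant e$ for a real number $e\in[-k,k]$, then
$$\sum_{i=1}^K\big(d_1(t_i)+\pi(t_i)\big)\leqslant K\log(16k^3)+\begin{cases}se&\text{if }e\leqslant0,\\ \delta e&\text{if }e\geqslant0.\end{cases}$$
\end{lemma}

\begin{proof}
Let $a$, $d$, $A$ and $D=D_{2K,A}$ refer to $H$ and $n_0$. For integers $v\geqslant-2n_0$, set $\gamma(v)=a(2n_0+v)-a(2n_0)+\sqrt{|v|}$. By \eqref{eq:a} and the choice of $A$,
$$\gamma(v)\leqslant d(v')+A\sqrt{|v'|}+d(v'')+A\sqrt{|v''|},\qquad v'=\lceil v/2\rceil,\quad v''=\lfloor v/2\rfloor.$$
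Therefore $\sum_{i\leqslant K}\gamma(v_i)\leqslant D(\sum_iv_i)$. The interpolation of $\sqrt{|v|}$ at the point $t/k$ is at least $\pi(t)/k$. So Lemma~\ref{le:conv} gives
$$d_1(t)+\pi(t)\leqslant\log(16k^3)+k\,\bar\gamma(t/k).$$

Let $\tau_i=(t_1+\dots+t_i)/k$, with $\tau_0=0$. Take $\xi$ uniformly distributed in $[0,1)$ and put $v_i=\lfloor\xi+\tau_i\rfloor-\lfloor\xi+\tau_{i-1}\rfloor$. Each $v_i$ is the floor or the ceiling of its mean $t_i/k$, and $\sum_iv_i$ is the floor or the ceiling of its mean $\tau_K$. Taking expectations,
$$\sum_i\bar\gamma(t_i/k)\leqslant\bar D(\tau_K)\leqslant\bar D(e/k).$$
The claim now follows from the three inequalities that define a corner.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{se:A}

Take $m_j=2j^2+3$. Choose $h_0$ so large that $\lambda_{j+1}\geqslant C_0m_j^3$ for all $j$.

\smallskip

\noindent$(i)$ Apply the first $J$ stages of $\omega$ to the free product $X_J*Z^4$, whose rate $\rho$ is at least $\log(|X_J|-1)\geqslant h_J$. By \eqref{eq:rates} and \eqref{eq:h}, the resulting group has rate at least
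$$\rho_0=(h_0-C)\prod_{j\geqslant0}(1-1/m_j)>0.$$
So it satisfies $f(n)\geqslant\rho_0n$ for every $n$. For fixed $n$ and large $J$, Lemma~\ref{le:local} shows that $f(n)=f_{G_\omega}(n)$. In view of \eqref{eq:balls}, item $(i)$ holds with $\beta=e^{\rho_0/2}$.

\smallskip

\noindent$(ii)$ By $(i)$, $\limsup_n\varphi_n\geqslant\beta$ everywhere. It remains to find small ratios at large radii near any given $\omega$. Fix $j$, replace $\omega_j$ by a large integer $k$, and leave the other coordinates unchanged. In the rest of this section, constants may depend on everything except $k$.

Say that a marked group $G$, depending on $k$, has \emph{slope $\theta$} if the following holds for every $K$. There is $C$ such that, for all large $k$, some $n_0\in[k,Ck]$ satisfies
\begin{equation}\label{eq:slope}
\sum_{i=1}^Kf_G(n_i)\leqslant Kf_G(n_0)+\theta e+C\log k\qquad\text{whenever }\sum_{i=1}^Kn_i\leqslant Kn_0+e,\quad0\leqslant e\leqslant k/C.
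\end{equation}
By Lemmas~\ref{le:create} and~\ref{le:stretch}, the group $\Conv_k(\Gate_{m_j}(G_{\omega,j+1}))$ has slope $C_0m_j^3$.

Suppose that $G'$ has slope $\theta$, and consider each construction in turn. All radii involved are $O(k)$, so $\Sigma_N(v)$ exceeds the maximum of $\sum_if_{G'}(n_i)$ by $O(\log k)$.

\begin{itemize}
\item Let $G=\Conv_{k'}(G')$, with $k'$ fixed. By Lemma~\ref{le:conv} and \eqref{eq:a}, $f_G(n)=2k'f_{G'}(\lfloor n/2k'\rfloor)+O(1)$. So $G$ has slope $\theta$, with the radius $2k'n_0$.

\item Let $G=\Gate_m(G')$, and let $n_0$ be the radius given by \eqref{eq:slope} for $G'$ and $KN$. Take the least multiple $n$ of $m$ with $u(n)\geqslant Nn_0$. Then $f_G(n)\geqslant Nf_{G'}(n_0)-O(1)$. Moreover, $\sum_{i\leqslant K}n_i\leqslant Kn+e$ implies $\sum_iu(n_i)\leqslant KNn_0+e+O(1)$. By Lemma~\ref{le:gate}$(a)$, $G$ has slope $\theta$.

\item Let $G=\Comp(G')$, let $n_0$ be the radius for $G'$ and $9K$, and put $n=27\lceil n_0/2\rceil+2$. Then $f_G(n)\geqslant9f_{G'}(n_0)-O(1)$. Moreover, $\sum_{i\leqslant K}n_i\leqslant Kn+e$ implies $\sum_i(2n_i/3+9)\leqslant9Kn_0+2e/3+O(1)$. By Lemma~\ref{le:comp}, $G$ has slope $2\theta/3$.
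\end{itemize}

There are $j+1$ compressors above the conveyor of length $k$. Hence the group at the top of the modified tower has slope $\theta_j=(2/3)^{j+1}C_0m_j^3$. Apply \eqref{eq:slope} with $K=1$ and $e=\lfloor k/C\rfloor$. By \eqref{eq:balls},
$$\log\frac{|B(2n_0+2e)|}{|B(2n_0+1)|}\leqslant\theta_je+C\log k.$$
The left-hand side is a sum of $2e-1$ terms $\log\varphi_n$ with $n\geqslant k$. For large $k$, one of them is at most $\theta_j$. Since $\theta_j\to0$ and the coordinates before $j$ were not changed, the set $\bigcup_{n\geqslant N}\{\varphi_n<1+\vep\}$ is dense for all $N$ and $\vep$.

This proves $(ii)$. The last assertion follows from \eqref{eq:baire} and the inequality $\varphi_n\geqslant1$. \hfill$\square$

\section{Proof of Theorem~\ref{thmB}}\label{se:B}

The estimates for the compressor have an error of several steps, which may round off a corner. We show that a weaker property, with almost the same steepness per letter, survives. The gates then turn this property back into a corner. Constants are again absolute.

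\begin{definition}
The radius $n$ is a \emph{$(K,p)$-ramp} of $G$ if $D_{K,A_*}(-e)\leqslant-pe$ for $e=0,1,\dots,K$. Here $A_*$ is the absolute constant fixed in the next proof.
\end{definition}

\begin{lemma}\label{le:sharpen}
Let $G'$ be marked by $(X',Z^4)$, and let $n'$ be an $(8K,p)$-ramp of $G'$ with $p\geqslant2A_*$. Then $n=12n'-3$ is a $(K,p,p/2)$-corner of $G=\Gate_3(G')$.
\end{lemma}

\begin{proof}
Let $d$ and $d'$ refer to $(G,n)$ and $(G',n')$, and let $A=1+3\log|Z^4|$. We have $u(n)=8n'$ and $u(n+t)\leqslant8n'+\lfloor2t/3\rfloor$. Apply both parts of Lemma~\ref{le:gate}, and use the convergence of $\sum_{t\in\mathbb Z}e^{-\sqrt{|t|}}$ to replace the sum in $\Sigma_8$ by a maximum. This gives an absolute constant $c$ such that
\begin{equation}\label{eq:gate}
d(t)\leqslant c+\max\Big\{\sum_{i=1}^8\big(d'(t_i)+\sqrt{|t_i|}\big)\colon\ \sum_{i=1}^8t_i=\lfloor2t/3\rfloor\Big\}.
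\end{equation}
Set $A_*=1+2(c+A)$. If $t\notin\{0,1\}$, then $|\lfloor2t/3\rfloor|\geqslant|t|/2$, so a maximizer in \eqref{eq:gate} has $\sum_i\sqrt{|t_i|}\geqslant\sqrt{|t|}/2$. Consequently,
\begin{equation}\label{eq:gate2}
d(t)+A\sqrt{|t|}\leqslant\sum_{i=1}^8\big(d'(t_i)+A_*\sqrt{|t_i|}\big).
\end{equation}
For $t=0$ this holds with all $t_i=0$. For $t=1$ it holds after adding $c+A\leqslant p/3$ to the right-hand side.

Now take $K$ integers with sum at most $e\in\{-1,0,1\}$, of which exactly $b$ are equal to $1$. The $8K$ associated integers in \eqref{eq:gate2} have sum at most $2(e-b)/3$, hence at most $-e'$, where $e'=\lceil2(b-e)/3\rceil\in[0,8K]$. By the ramp property, the corresponding sum in $D_{K,A}(e)$ is at most $p(b/3-e')$. Finally, $e'\geqslant1+b/3$ if $e=-1$, $e'\geqslant b/3$ if $e=0$, and $e'\geqslant(b-1)/3$ if $e=1$. The three resulting bounds are $-p$, $0$ and $p/3$.
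\end{proof}

\begin{lemma}\label{le:ramp}
Let $G=\Comp(\Conv_k(H))$ be marked by $(X,Z^4)$. Assume that $\lambda=\log|X|$ exceeds a suitable absolute constant and that $K\lambda^2\leqslant k\leqslant e^\lambda$. If $H$ has an $(18K,s,s/2)$-corner $n_0$ with $\lambda\leqslant s\leqslant2\lambda$, then $G$ has a $(K,\frac23s-2\lambda^{2/3})$-ramp at a radius larger than $n_0$.
\end{lemma}

\begin{proof}
Let $n_1=2kn_0$ and $d_1$ be as in Lemma~\ref{le:stretch}. Put $n_2=27n_1/2+2$, $F(t)=f_G(n_2+t)-f_G(n_2)$ and $\sigma=2s/3$.

By Lemma~\ref{le:comp} and the bound $\sum_te^{-\pi(t)/2}\leqslant C$, for each $t$ there are integers $v_1,\dots,v_9$, with sum in $[2t/3,2t/3+11]$, such that
$$F(t)\leqslant C\lambda+\sum_i\big(d_1(v_i)+\pi(v_i)/2\big).$$
Also, $\sum_i\pi(v_i)\geqslant\frac23\pi(t)-11$. Hence $F(t)+\pi(t)/3\leqslant C\lambda+\sum_i(d_1(v_i)+\pi(v_i))$. Let $L\leqslant K$ and $|e|\leqslant k$. Applying Lemma~\ref{le:stretch} to $9L$ integers with sum at most $2e/3+11L$, we obtain
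\begin{equation}\label{eq:F}
\sum_{i=1}^L\big(F(t_i)+\pi(t_i)/3\big)\leqslant CL\lambda+\min(\sigma e,\sigma e/2)\qquad\text{whenever }\sum_{i=1}^Lt_i\leqslant e.
\end{equation}

We next choose the radius. Let $I=[\sigma-2\lambda^{2/3},\sigma-\lambda^{2/3}]$. For $p\in I$, consider the maximizers of $F(t)-pt$ among the integers $|t|\leqslant k$. The maximum is non-negative because $F(0)=0$. On the other hand, \eqref{eq:F} with $L=1$ gives $F(t)-pt\leqslant C\lambda-\lambda^{2/3}|t|$. So every maximizer satisfies $|t|\leqslant C\lambda^{1/3}$.

The values of $p$ for which a given $t$ is a maximizer form a closed interval, and at most $C\lambda^{1/3}$ such intervals cover $I$. Therefore some $t_*$ is a maximizer for all parameters in an interval $[p-\eta,p+\eta]\subset I$, with $\eta\geqslant\lambda^{1/3}/C\geqslant A_*$. At the radius $n=n_2+t_*>n_0$ we have $d(t)=F(t_*+t)-F(t_*)$, and so
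\begin{equation}\label{eq:near}
d(t)\leqslant pt-A_*|t|\qquad\text{for }|t|\leqslant k/2.
\end{equation}

Let $\sum_{i=1}^Kt_i\leqslant-e$, with $0\leqslant e\leqslant K$. We must show that $\sum_i(d(t_i)+A_*\sqrt{|t_i|})\leqslant-pe$. If all $|t_i|\leqslant k/2$, this follows from \eqref{eq:near}. Otherwise, apply \eqref{eq:F} to the integers $t_*+t_i$, whose sum is at most $CK\lambda^{1/3}\leqslant k$. Since $F(t_*)\geqslant pt_*\geqslant-C\lambda^{4/3}$, we get
$$\sum_i\big(d(t_i)+\pi(t_i)/3\big)\leqslant CK\lambda^{4/3}.$$
As $k$ is large, the function $A_*\sqrt{|t|}-\pi(t)/3$ is at most $C$ everywhere and at most $-k/12$ for $|t|>k/2$. Hence
$$\sum_i\big(d(t_i)+A_*\sqrt{|t_i|}\big)\leqslant CK\lambda^{4/3}-k/12\leqslant-2\lambda K\leqslant-pe.$$
So $n$ is a $(K,p)$-ramp, and it remains a ramp when $p$ is decreased.
\end{proof}

We can now prove Theorem~\ref{thmB}. Take $m_j=3$ and $\omega_j=2^{h_j}$ for all $j$. Write
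$$G_j=G_{\omega,j},\qquad H_j=\Gate_3(G_{j+1}),\qquad\text{so that}\quad G_j=\Comp(\Conv_{\omega_j}(H_j)).$$
By \eqref{eq:rates}, $\rho(G_0)=(4/9)^j\rho(G_j)\leqslant(4/9)^j(\lambda_j+C)$. This tends to $0$ by \eqref{eq:h}, so $G_0$ has subexponential growth.

Put $K_j=144^j$ and $p_j=\lambda_j-100\lambda_j^{2/3}$. We have $\frac32\lambda_j-C\leqslant\lambda_{j+1}\leqslant\frac32\lambda_j$ and $(2/3)^{1/3}<0.88$. So, if $h_0$ is large, then for all $j$
$$K_j\lambda_j^2\leqslant\omega_j\leqslant e^{\lambda_j},\qquad2A_*\leqslant\lambda_j\leqslant p_{j+1}\leqslant2\lambda_j,\qquad\tfrac23p_{j+1}-2\lambda_j^{2/3}\geqslant p_j.$$

Fix a depth $J$. By Lemma~\ref{le:create}, the group $H_J$ has an $(18K_J,p_{J+1},p_{J+1}/2)$-corner. Suppose that $H_j$ has an $(18K_j,p_{j+1},p_{j+1}/2)$-corner. By Lemma~\ref{le:ramp}, $G_j$ has a $(K_j,p_j)$-ramp. If $j\geqslant1$, then $K_j=8\cdot18K_{j-1}$, and Lemma~\ref{le:sharpen} gives an $(18K_{j-1},p_j,p_j/2)$-corner of $H_{j-1}$. Each application increases the radius. Thus $G_0$ has a $(1,p_0)$-ramp at some radius $n>J$, and in particular
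$$f_{G_0}(n)-f_{G_0}(n-1)\geqslant p_0.$$
By \eqref{eq:balls}, $|B(2n-1)|/|B(2n-2)|\geqslant6^{-8}e^{p_0}$. This bound does not depend on $J$, so $\limsup_n\varphi_n\geqslant6^{-8}e^{p_0}$.

Finally, $e^{\lambda_0}\leqslant|S|\leqslant e^{\lambda_0}+6^4$, and $p_0/\lambda_0\to1$ as $h_0\to+\infty$. The theorem follows by taking $h_0$ large. \hfill$\square$

\section{Proof of Corollary~\ref{corC}}\label{se:C}

Let $(G,S)$ be the group constructed in Section~\ref{se:B} for $\vep=1/2$, and note that $1\in S$. The group $G\times\{\pm1\}$ has subexponential growth and is generated by $S\times\{-1\}$. For $n\geqslant1$, its ball of radius $n$ is
$$\big(B(n)\times\{(-1)^n\}\big)\cup\big(B(n-1)\times\{(-1)^{n-1}\}\big).$$
Let the group act on $\{\pm1\}$ through its second factor. Every non-constant function on this set is an affine function of $x\mapsto x$ with non-zero slope, so it suffices to consider $x\mapsto x$. At either point, its average over the ball of radius $n$ has absolute value
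$$\frac{|B(n)|-|B(n-1)|}{|B(n)|+|B(n-1)|}=\frac{\varphi_{n-1}-1}{\varphi_{n-1}+1}.$$
This sequence has lower limit $0$ by \eqref{eq:implications}, and positive upper limit by Theorem~\ref{thmB}. \hfill$\square$

\end{document}
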